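\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathscr B}
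\newcommand{\sH}{\mathscr H}
\newcommand{\sX}{\mathscr X}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{Twisted Verlinde numbers and dormant opers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an adjoint simple group over an algebraically closed field whose characteristic $p$ exceeds the Coxeter number $h$. Let a cyclic group $\Gamma$ act on $G$ by diagram automorphisms and on a pointed curve $\Sigma$. We determine the number, counted with multiplicity, of $\Gamma$-equivariant $G$-opers on $\Sigma$ with zero $p$-curvature and prescribed exponents. For simply-laced $G$, it is the dimension of the space of twisted conformal blocks of level $p-h$, up to an explicit factor coming from the center. For trivial $\Gamma$, the result extends Joshi's formula from $\mathrm{PGL}_n$ to all simple groups and all exponents. In the non-simply-laced types the answer is governed by the fusion ring of a twisted affine Lie algebra. The main step is a Kac--Walton formula for opers, which we deduce from an identity of cycles on an affine Steinberg stack. The ramification types are restricted only when $\Gamma$ acts by triality.
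\end{abstract}

\tableofcontents

\section{Introduction}

The Wess--Zumino--Witten model assigns a space of conformal blocks to a pointed curve, a simple Lie algebra and a level. These spaces factorize when the curve acquires a node \cite{TUY}. Their dimension is therefore determined by the case of three points on $\bbP^1$, where it is an alternating sum over an affine Weyl group, the Kac--Walton formula. Diagonalizing this rule gives the Verlinde formula \cite{Fa}.

When a finite group acts on both the curve and the Lie algebra, one obtains twisted conformal blocks \cite{HK1}. Hong and Kumar \cite{HK2} reduced the computation of their dimension to diagram automorphisms. Assuming a vanishing conjecture, they derived twisted Kac--Walton and Verlinde formulas, using the twisted fusion rings of Hong \cite{Ho1,Ho2}. Deshpande and Mukhopadhyay \cite{DM} obtained a Verlinde formula by categorical methods. These formulas are sums of signed integers or of complex numbers, and one would like to know what they count.

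A candidate comes from characteristic $p$. An oper is called \emph{dormant} if its $p$-curvature vanishes. Mochizuki \cite{Mo} counted the dormant $\mathrm{PGL}_2$-opers on stable curves and found the combinatorics of $\mathfrak{sl}_2$ fusion rules; see also \cite{LP,Os}. Joshi and Pauly \cite{JP} related dormant $\mathrm{PGL}_n$-opers to Quot schemes, and Joshi \cite{J} conjectured a formula of Verlinde type for their number on a curve without marked points. Wakabayashi \cite{W1,W2} proved this conjecture for $p$ large, by means of the Vafa--Intriligator formula. He also developed the moduli theory for general groups, in which the numbers of dormant opers are governed by a fusion ring. To our knowledge, the structure constants of this ring were known beyond $\mathrm{PGL}_2$ only in special cases, and no formula was known for an exceptional group.

We solve this counting problem for all simple groups and all $p>h$, and also in the presence of diagram automorphisms. Our main result, Theorem \ref{main}, concerns a connected $\Gamma$-cover, with $\Gamma=\la\sigma\ra$, of a pointed curve of genus $g$, having $2a$ branch points. It asserts that the scheme of equivariant dormant opers with labels $\lambda_1,\dots,\lambda_n$ has length
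\[
\sum_{t\in\cA_\sigma}\chi_{\lambda_1}(t)\cdots\chi_{\lambda_n}(t)
\left(\frac{p^r}{\Delta(t)}\right)^{g-1+a}\left(\frac{\Delta_\sigma(t)}{p^{r_\sigma}}\right)^{a}.
\]
Here $\cA_\sigma$ is the set of $\sigma$-stable regular conjugacy classes of order $p$ in the complex dual group; the remaining notation is explained in Section \ref{prelim}. For simply-laced $G$ this is the twisted Verlinde number of \cite[Theorem 6.9]{HK2} at level $p-h$, divided by an explicit factor (Corollary \ref{blocks}). For non-simply-laced $G$, twisted affine Lie algebras appear even though $\Gamma$ is trivial: the three-point numbers are structure constants of Hong's ring (Corollary \ref{hong}).

In Section \ref{descent} we describe connections near their poles by descent along Frobenius. In Section \ref{degen} we show that dormant opers form a finite flat family over the stack of admissible covers, and that their number factorizes. For trivial $\Gamma$, finiteness and factorization are found in \cite{W2} under stronger hypotheses on $p$. We give proofs because we need the equivariant statements.

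In Section \ref{KW} we prove the Kac--Walton formula for opers, Theorem \ref{KWthm}. We let the exponent at $0\in\bbP^1$ move away from its integral value. The connections that result correspond to Higgs bundles on $\bbP^1$ with two poles, and the components of the stack of these Higgs bundles are indexed by the affine Weyl group. When the exponent returns to its integral value, the alternating sum of the components specializes to the zero section, which is the dormant locus. Intersecting with the opers gives the formula, but with an unknown Weyl-invariant function in the place of a character. In Section \ref{Ver} we identify this function and deduce the main theorem.

Several ideas are borrowed. The specialization of cycles is an affine form of the construction of Springer representations in \cite{KL,CG}. The passage to Higgs bundles is an elementary case of the correspondence of \cite{OV}. The finiteness argument follows \cite{Mo,JP,BT,W2}, and Lemma \ref{unit} adapts a normal form from \cite{FG}. The analogous count in characteristic zero, of monodromy-free opers by tensor product multiplicities, was obtained from the Gaudin model in \cite{FFR,Ry}. Our proof uses neither that count, nor Quot schemes, nor conformal blocks. Throughout, ``number'' means the length of a finite scheme; we make no assertion about reducedness.

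\section{Preliminaries}\label{prelim}

\subsection{Weights and characters}

Let $k$ be an algebraically closed field of characteristic $p$. Let $G$ be a simple group of adjoint type over $k$, of rank $r$ and Coxeter number $h$. \emph{We assume throughout that $p>h$.} Fix a pinning, with Borel subgroup $B=TU$, opposite Borel subgroup $B^-$ and Weyl group $W$. Let $\Gamma=\la\sigma\ra$ be a cyclic group of diagram automorphisms, of order $m\in\{1,2,3\}$.

Let $\check G$ be the simply-connected complex group dual to $G$, with maximal torus $\check T$. Its weight lattice is $P=X_*(T)$, and we write $Q$ for its root lattice. The prime $p$ does not divide $2m|P/Q|$.

For $\tau\in\Gamma$, let $P_\tau$ be the lattice of coinvariants, $\mu\mapsto\bar\mu$ the projection, $r_\tau$ the rank of $P_\tau$, and $M_\tau$ the image of $Q$. Summing over the powers of $\tau$ gives an injection $\Nm:P_\tau\to P^\tau$. Let $\check G_\tau$ be the fixed group of the standard automorphism attached to $\tau$ in \cite[\S5.1]{HK2}. It is $\check G^\tau$, except that it is $\mathrm{Sp}_{2n}$ in the case of type $A_{2n}$ with $\tau\ne1$. It is simply-connected, with maximal torus $\check T^\tau$, weight lattice $P_\tau$ and Weyl group $W^\tau$.

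Let $\rho_\tau$ be the sum of the fundamental weights of $\check G_\tau$, let $\chi_\lambda$ be its irreducible characters, and put $\lambda^*=-w_0\lambda$. Set $\Delta_\tau=\prod_\alpha(1-e^\alpha)$, the product over all roots of $\check G_\tau$. Let $\check\theta_\tau$ be its highest coroot, or twice its highest short coroot in the exceptional case above. Define
\[
D_\tau=\{\lambda\in P_\tau\text{ dominant}:\la\lambda,\check\theta_\tau\ra\le p-h\},\qquad D^0_\tau=D_\tau\cap M_\tau .
\]
Then $D_\tau+\rho_\tau$ is the set of points of $P_\tau$ in the open fundamental alcove of $W^\tau\ltimes pM_\tau$ (cf.\ \cite[\S5.2]{HK2}). We write $\rho,\Delta$ for $\rho_1,\Delta_1$. For $\lambda\in D_\tau$ put
\[
\kappa(\lambda)=\Nm(\lambda+\rho_\tau).
\]
We use the same symbol for its reduction in $\ft^\tau(\bbF_p)$.

\begin{lemma}\label{labels}
The elements $\kappa(\lambda)$, $\lambda\in D_\tau^0$, represent the $W^\tau$-orbits of those elements of $\ft^\tau(\bbF_p)$ which are regular in $\fg$. These orbits are free.
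\end{lemma}
\begin{proof}
The norm induces a bijection $(\rho_\tau+M_\tau)/pM_\tau\to\ft^\tau(\bbF_p)$. For a root $\alpha$ of $G$, the function $x\mapsto\la\alpha,\Nm x\ra$ is a coroot of $\check G_\tau$ multiplied by $1$ or $m$, and every coroot arises in this way. Hence $\Nm x$ is regular modulo $p$ exactly when $x$ lies on no wall of $W^\tau\ltimes pM_\tau$. This group permutes its alcoves simply transitively.
\end{proof}

Let $\cA_\tau$ be the set of $W^\tau$-orbits of regular elements in the $p$-torsion subgroup $\check T^\tau[p]$. For a function $F$ on $\cA_\tau$, put
\[
\la F\ra_\tau=p^{-r_\tau}\sum_{t\in\cA_\tau}F(t)\Delta_\tau(t).
\]

\begin{lemma}\label{fourier}
\begin{enumerate}
\item The $\chi_\lambda$, $\lambda\in D^0_\tau$, form a basis of the functions on $\cA_\tau$, and $\la\chi_\lambda\chi_\nu\ra_\tau=\delta_{\nu,\lambda^*}$. Consequently
\begin{equation}\label{column}
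\sum_{\lambda\in D_\tau^0}\chi_\lambda(t)\chi_{\lambda^*}(t')=\delta_{t,t'}\,p^{r_\tau}/\Delta_\tau(t).
\end{equation}
\item Let $\eta=\sum\eta[\gamma]e^\gamma\in\bbZ[M_\tau]$ be $W^\tau$-invariant, and let $\lambda,\nu\in D^0_\tau$. Then
\[
\la\chi_\lambda\,\eta\,\chi_\nu\ra_\tau=\sum_{u\in W^\tau,\ \delta\in M_\tau}\sgn(u)\,\eta[u(\nu^*+\rho_\tau)+p\delta-\lambda-\rho_\tau].
\]
\item $\cA_\tau$ is the set of $\tau$-fixed points of $\cA_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $J_\lambda=\sum_u\sgn(u)e^{u(\lambda+\rho_\tau)}$. By Lemma \ref{labels}, the $J_\lambda$ form an orthogonal basis of the anti-invariant functions on $\check T^\tau[p]$, and each has mean square $|W^\tau|$. Anti-invariant functions vanish at the non-regular points, and $W^\tau$ acts freely on the regular ones. Since $\chi_\lambda=J_\lambda/J_0$ and $\Delta_\tau=|J_0|^2$, we get (1). Expanding the mean of $\eta J_\lambda\overline{J_{\nu^*}}$ gives (2).

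For (3), note that $\tau$ preserves the fundamental alcove of $\check G$, so a $\tau$-fixed class has a $\tau$-fixed representative. The roots of $\check G$ restrict to roots or half-roots of $\check G_\tau$, so the two notions of regularity agree on $\check T^\tau[p]$. Finally, two $\tau$-fixed regular elements which are $W$-conjugate are $W^\tau$-conjugate, because $W$ acts freely.
\end{proof}

\subsection{Opers}\label{opers}

Grade $\fg=\bigoplus\fg_j$ by height, and let $f\in\fg_{-1}$ be the sum of the negative simple root vectors. Let $\fc=\fg/\!\!/G=\ft/W$. We use the following facts, valid for $p>h$ (cf.\ \cite{Sp,Ri}). The adjoint representation of $\fg$ is faithful and has a nondegenerate invariant form. The map $\ad f:\fg_j\to\fg_{j-1}$ is injective for $j\ge0$ and surjective for $j\le0$. Choose a graded $\Gamma$-stable complement $V=\bigoplus V_j$ to $[f,\fu]$ in $\fb$. Its degrees are the exponents of $G$, all elements of $f+V$ are regular, and
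\[
U\times(f+V)\xrightarrow{\ \sim\ }f+\fb,\qquad f+V\xrightarrow{\ \sim\ }\fc .
\]

Let $X$ be a stable $n$-pointed curve of genus $g$, or a family of such curves. Let $\Sigma\to X$ be an admissible $\Gamma$-cover, not necessarily connected. Thus $\Gamma$ acts freely away from the marked points and the nodes, and the action is balanced at the nodes. We mark all the points above the marked points of $X$, and choose one point $p_i$ in each fiber. Let $\tau_i\in\Gamma$ be the ramification type at $p_i$. Let $\omega$ be the dualizing sheaf of $\Sigma$ twisted by the marked points. It is ample, and is pulled back from $X$.

A \emph{connection} on a $G$-bundle $E$ lifts, $\cO$-linearly, each local section $\partial$ of $\omega^{-1}$ to an invariant vector field $\nabla_\partial$ on $E$. It may thus have simple poles at the marked points. The negative of a residue is called the \emph{exponent}. The $p$-curvature is $\psi(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$, a horizontal section of $\ad E$ when $\partial^p=\partial$. The connection is \emph{dormant} if $\psi=0$.

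An \emph{oper} is a connection together with a $B$-reduction such that locally
\[
\nabla_\partial=\partial+f+b,\qquad b\in\fb\otimes\cO,
\]
for a generator $\partial$ of $\omega^{-1}$ and a suitable frame of the reduction \cite{BD}. Given $\partial$, there is a unique frame in which $b$ lies in $V\otimes\cO$. We call this the \emph{canonical form}, and write $b=\sum b_j$ with $b_j\in V_j\otimes\cO$. In particular opers have no automorphisms.

Multiplying $\partial$ by a unit $c$ replaces $b_j$ by $c^{j+1}b_j$ plus a differential polynomial in $c^{\pm1}$ and the $b_i$ with $i<j$. The sheaf of opers is therefore a tower of torsors under the sheaves $V_j\otimes\omega^{j+1}$, which have no $H^1$. So opers are represented by an iterated affine bundle $\Op(\Sigma)$ over the base. Equivariant opers form the fixed subscheme $\Op(\Sigma)^\Gamma$. Let $Z(\Sigma)\subset\Op(\Sigma)^\Gamma$ be the closed subscheme of dormant ones.

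In canonical form, the residue at $p_i$ of an equivariant oper lies in $f+V^{\tau_i}$, so it is regular. If the oper is dormant, the residue satisfies $Y^{[p]}=Y$. It is then regular semisimple, and the equation $Y^{[p]}=Y$ is \'etale on $\ft^{\tau_i}$. By Lemma \ref{labels}, the exponent is, \'etale locally on the base, $G^{\tau_i}$-conjugate to $\kappa(\lambda_i)$ for a unique $\lambda_i\in D^0_{\tau_i}$. We call $\lambda_i$ the \emph{label}. The labels decompose $Z(\Sigma)$ into open and closed subschemes $Z(\Sigma,\vec\lambda)$.

Put
\begin{equation}\label{d}
d=(g-1)\dim\fg+\tfrac12\sum_{i=1}^n(\dim\fg-r_{\tau_i}).
\end{equation}

\begin{lemma}\label{equations}
Let $(E,\nabla)$ underlie an equivariant oper on an admissible cover $\Sigma$ over $k$.
\begin{enumerate}
\item $\ad E$ has no nonzero global horizontal section.
\item Consider an equivariant deformation of $(\Sigma,E,\nabla)$ over a complete local Noetherian $k$-algebra $R$ with residue field $k$. There are $F_1,\dots,F_d\in R$ with the following property. The oper structure extends over an Artinian local $R$-algebra if and only if the $F_i$ vanish there, and the extension is then unique.
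\end{enumerate}
\end{lemma}
\begin{proof}
The $B$-reduction filters $\ad E$, with graded pieces $\fg_j\otimes\omega^j$. The connection maps $\Fil^j$ to $\Fil^{j-1}\otimes\omega$ and induces $\ad f$ on the graded pieces. So it is injective on $\Fil^0$, and
\begin{equation}\label{linear}
\nabla:\ad E/\Fil^0\longrightarrow(\ad E/\Fil^{-1})\otimes\omega
\end{equation}
is a surjection of sheaves. Its kernel $\cV$ is filtered by the sheaves $\fg^f_{-e}\otimes\omega^{-e}$ with $e\ge1$. Hence $H^0(\cV)=0$, which gives (1).

Consider a small extension of Artinian $R$-algebras with kernel $J$, and an oper structure over the quotient. The map \eqref{linear} is the linearization of the oper condition on a $B$-reduction. So the structure lifts locally, and the local lifts form a torsor under $\cV\otimes J$. A global lift is therefore unique, hence equivariant, and the obstruction to its existence lies in $H^1(\cV)^\Gamma\otimes J$. By uniqueness, the oper condition is represented by a quotient $R/I$. The obstruction for $R/(\mathfrak mI+\mathfrak m^N)\to R/(I+\mathfrak m^N)$, with $N$ large, has coordinates which generate $I/\mathfrak mI$. Thus $I$ is generated by $\dim H^1(\cV)^\Gamma$ elements.

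This dimension is an Euler characteristic, so we may compute it on a smooth curve. The eigenvalues of $\tau_i$ on $\fg^f$ are those on $\ft$, and are stable under inversion. The exponents of $G$ add up to $\dim U$. Riemann--Roch on $X$ now gives
\[
\dim H^1(\cV)^\Gamma=r(g-1)+(2g-2+n)\dim U+\tfrac12\sum_i(r-r_{\tau_i})=d.\qedhere
\]
\end{proof}

\section{Descent along Frobenius}\label{descent}

\subsection{Dormant connections and Iwahori subgroups}

Let $\tau\in\Gamma$ act faithfully on a local parameter $x$ by scaling, and put $y=x^p$. Let $I\subset G(k[[y]])^\tau$ be the Iwahori subgroup of elements whose value at $y=0$ lies in $B$. Let $I^+$ be its pro-unipotent radical, so that $\Lie I/\Lie I^+=\ft^\tau$.

Fix $\lambda\in D_\tau$ and a $k$-algebra $R$. We say that an equivariant connection on $\Spec R[[x]]$ has \emph{type $\lambda$} if, \'etale locally on $R$, its fiber at $x=0$ has an invariant frame in which the exponent is $\kappa(\lambda)$. Lift $\lambda+\rho_\tau$ to $\tilde\lambda\in P$, and let $n_\lambda\in T(k((x)))^\tau$ be the norm of $x^{\tilde\lambda}$. It is the product of $x^{\kappa(\lambda)}$ and a constant.

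\begin{lemma}\label{cartier}
Dormant connections $(E,\nabla)$ of type $\lambda$ are equivalent to $I$-torsors $\cF$. If $\mathbf f$ is the Frobenius pullback of a frame of $\cF$, then $\mathbf f$ is horizontal and $\mathbf f\,n_\lambda^{-1}$ is a frame of $E$. The invariant horizontal sections of $\ad E$ are the sections of $\ad\cF$. The value of such a section at $x=0$ is its image in $\Lie I/\Lie I^+$.
\end{lemma}
\begin{proof}
A vector field $D$ with $D^p=D$ is the same as an action of $\mu_p$. So a dormant connection is an equivariant structure for the linearly reductive group $\mu_p\times\la\tau\ra$. An isomorphism between the fibers of two equivariant bundles at $x=0$ lifts to the formal disc. Hence every dormant connection of type $\lambda$ is locally isomorphic to $x\partial_x-\kappa(\lambda)$, which has the horizontal frame $n_\lambda$.

Let $A\in G(R[[x]])$ be an automorphism of this connection. Then $A(0)$ centralizes a regular element of $\ft$, so it lies in $T$, and $A$ lies in the big cell. The element $n_\lambda^{-1}An_\lambda$ is a function of $y$. The condition on its coordinate along a root $\alpha$ is that the order in $y$ be at least $-\la\alpha,\kappa(\lambda)\ra/p$. These elements form the Iwahori subgroup of $G(k((y)))$ attached to the point $\kappa(\lambda)/p$. Its $\tau$-fixed subgroup is the parahoric subgroup of the twisted loop group attached to $(\lambda+\rho_\tau)/p$ (cf.\ \cite{PR}). This point lies in the open fundamental alcove of $W^\tau\ltimes M_\tau$, so the subgroup is $I$. The same computation applies to the Lie algebra.
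\end{proof}

Away from the poles, dormant connections descend by Cartier's theorem. Thus on a smooth curve, equivariant dormant connections of given types are equivalent to torsors on the Frobenius twist of $X$, with Iwahori level at the marked points.

\subsection{Jordan decomposition}\label{jordan}

Suppose that $\partial^p=\partial$. Write $D=\nabla_\partial$ and $\psi=D^p-D$. If $\psi$ is nilpotent or topologically nilpotent, set
\begin{equation}\label{JD}
\phi=-\sum_{j\ge0}\psi^{[p]^j},\qquad D_0=D-\phi .
\end{equation}
Then $\phi$ commutes with $D$, and $\phi^{[p]}-\phi=\psi$. Hence $D_0^p=D_0$. Conversely, suppose $D_0$ is dormant and $\phi$ is horizontal and (topologically) nilpotent. Then $D=D_0+\phi$ has the decomposition \eqref{JD}. The connection $D$ is dormant exactly when $\phi=0$.

We first apply this at an unramified point, with $\partial=x\partial_x$. Let $\mu\in D_1$, and let $(E,\nabla)$ have type $\mu$. Then $\psi\equiv0\bmod x$, so \eqref{JD} converges, and $D_0$ has type $\mu$. By Lemma \ref{cartier} we obtain a $G$-bundle $\cF$ on $\Spec R[[y]]$, a $B$-reduction of its fiber at $y=0$, and a section $\phi$. We call the singularity \emph{apparent of type $\mu$} if $\phi$ vanishes at $y=0$ as a section of the adjoint bundle of this $G$-bundle. This is a closed condition on $\Spec R$, and it holds for dormant connections.

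\begin{lemma}\label{apparent}
Connections $(E,\nabla)$ with an apparent singularity of type $\mu$ are equivalent to connections $(E^{\reg},\nabla)$ without a pole, together with a $B$-reduction of the fiber at $x=0$. The two connections agree away from $x=0$. A suitable frame of $E^\reg$, multiplied by $x^{-\kappa(\mu)}$, is a frame of $E$.
\end{lemma}
\begin{proof}
A connection without a pole also has $\psi(x\partial_x)\equiv0\bmod x$, and its $D_0$ has no pole. By Cartier's theorem, such connections are equivalent to pairs $(\cF,\phi)$ with $\phi(0)=0$. For any such pair and any $B$-reduction at $y=0$, the section $\phi$ vanishes at $x=0$ also as a section of $\ad E$, because $|\la\alpha,\kappa(\mu)\ra|<p$ for all roots $\alpha$. So both categories are described by the same data.
\end{proof}

\section{Reduction via degenerations}\label{degen}

\begin{lemma}\label{valuative}
Let $\Sigma$ be a family over a discrete valuation ring, and consider an oper on the generic fiber. Suppose that the invariant polynomials of $\psi(\partial)$ are integral at each generic point of the special fiber, where $\partial$ is a local generator of $\omega^{-1}$. Then the oper extends to $\Sigma$.
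\end{lemma}
\begin{proof}
Write the oper in canonical form $\partial+f+\sum b_j$. As the special fiber is reduced, it suffices to show that the $b_j$ are integral at its generic points. Suppose this fails at one of them. After a ramified extension, there is $\hbar$ in the maximal ideal such that all the $\hbar^{j+1}b_j$ are integral there, and their sum has nonzero reduction $\bar b$. We have
\[
\Ad(\rho(\hbar))(\hbar\nabla_\partial)=\hbar\partial+f+\sum\hbar^{j+1}b_j .
\]
Hence $\Ad(\rho(\hbar))(\hbar^p\psi(\partial))$ is integral and reduces to $(f+\bar b)^{[p]}$. Since $\bar b\ne0$, this element is not nilpotent. But the invariant polynomials of positive degree of $\hbar^p\psi(\partial)$ reduce to zero, a contradiction.
\end{proof}

\begin{theorem}\label{flat}
For a family of admissible covers over a $k$-scheme $S$ of finite type, the morphism $Z(\Sigma)\to S$ is finite and flat.
\end{theorem}
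\begin{proof}
The morphism is affine, and it is proper by Lemma \ref{valuative}. So it is finite.

Fix a closed point of $Z(\Sigma)$, and let $\cK$ be the sheaf of horizontal sections of $\ad E$. It is coherent on the Frobenius twist of the curve. \'Etale locally, $\omega^{-1}$ has a generator with $\partial^p=\partial$: take $x\partial_x$, or $x\partial_x-x'\partial_{x'}$ at a node. There a dormant connection is a $\mu_p$-equivariant structure. By linear reductivity, dormant connections lift locally over small extensions, uniquely up to isomorphism. Since $H^2(\cK)=0$, and $H^0(\cK)=0$ by Lemma \ref{equations}(1), the equivariant dormant deformations are represented by a power series ring over $\hat\cO_{S,s}$ in $\dim H^1(\cK)^\Gamma$ variables.

We claim that this number is $d$. On the normalization, Lemma \ref{cartier} identifies $\cK^\Gamma$ with the adjoint bundle of a torsor with Iwahori level at the marked points and at the branches of the nodes. The lattices $\Lie I$ and $\Lie I^+$ are mutual annihilators for the residue pairing with $dy/y$. Comparing the adjoint bundle with its dual, we see that each special point of type $\tau$ contributes $-\frac12(\dim\fg-r_\tau)$ to its degree. Matching the values at a node imposes $r_\tau$ conditions. So each node contributes $-\dim\fg$ in all, and $\chi(\cK^\Gamma)=-d$.

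By Lemma \ref{equations}(2), the completed local ring of $Z(\Sigma)$ is therefore
\[
\hat\cO_{S,s}[[t_1,\dots,t_d]]/(F_1,\dots,F_d).
\]
Its closed fiber is finite. So the $F_i$ form a regular sequence in that fiber, and the ring is flat over $\hat\cO_{S,s}$.
\end{proof}

Let $N_\Sigma(\vec\lambda)$ be the length of $Z(\Sigma,\vec\lambda)$. The stack of connected admissible $\Gamma$-covers with given $g$ and given ramification types is connected. Over $\mathbb C$ this is \cite[Remark 8.11]{HK1}. It follows over $k$ because the stack is smooth and proper in characteristics prime to $m$ \cite{BR}. Hence, for connected $\Sigma$, the number $N_\Sigma(\vec\lambda)$ depends only on $g$, the $\tau_i$ and the labels. When $\Gamma$ is trivial we denote it by $N_g(\vec\lambda)$.

\begin{proposition}\label{glue}
Let $q$ be a node of $\Sigma$ whose stabilizer is generated by $\tau$. Let $\tilde\Sigma$ be the normalization along $\Gamma\cdot q$, with the two points above $q$ as new chosen marked points. Then
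\[
N_\Sigma(\vec\lambda)=\sum_{\nu\in D^0_\tau}N_{\tilde\Sigma}(\vec\lambda,\nu,\nu^*).
\]
\end{proposition}
\begin{proof}
A generator of $\omega^{-1}$ near $q$ restricts to $x\partial_x$ and $-x'\partial_{x'}$ on the two branches. By the canonical form, an oper on $\Sigma$ is an oper on $\tilde\Sigma$ for which the residue at one branch and the negative of the residue at the other have the same image in $\fc$. The $p$-curvature vanishes on $\Sigma$ if and only if it vanishes on $\tilde\Sigma$. Since labels are locally constant, we get $Z(\Sigma,\vec\lambda)=\coprod_\nu Z(\tilde\Sigma,\vec\lambda,\nu,\nu^*)$ as schemes.
\end{proof}

\begin{lemma}\label{unit}
For $\mu,\nu\in D_1^0$ we have $N_0(0,\mu,\nu)=\delta_{\nu,\mu^*}$.
\end{lemma}
\begin{proof}
We first show that a dormant oper over a ring $R$, with label $0$ at $x=0$, is the same as a dormant oper for which this point is not marked. Conjugating by $U(R)$, write it as
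\[
x\partial_x+f-\rho+\sum_{i\ge1}x^ic_i,\qquad c_i\in\fb\otimes R .
\]
A gauge transformation in $U$ congruent to $1+x^iv$ modulo $x^{i+1}$ changes $c_i$ by $-(i+\ad(f-\rho))v$. Followed by projection, this operator is invertible on $\bigoplus_{j>i}\fg_j$: it is triangular, with diagonal entries $i-j$, and $0<j-i<p$. So we may assume that $c_i\in\bigoplus_{j\le i}\fg_j\otimes R$ for all $i$. Applying $\Ad(x^{-\rho})$ gives $x\partial_x+xf+c(x)$, with $c(x)\in\fb\otimes R[[x]]$ and $c(0)\in\fu\otimes R$. Dormancy gives $c(0)^{[p]}=c(0)$, so $c(0)=0$. Thus the oper is regular at $x=0$. The converse follows by applying $\Ad(x^\rho)$.

We are reduced to opers on $\bbP^1$ marked only at $0$ and $\infty$. Their canonical form is $z\partial_z+f+b$ with $b\in V$ constant. The label $\mu$ at $0$ determines a single reduced point $b$. Then $f+b$ is conjugate to $-\kappa(\mu)$, so the oper is dormant and has label $\mu^*$ at $\infty$.
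\end{proof}

\section{Kac--Walton formula for dormant opers}\label{KW}

In this section $\Sigma=\bbP^1$, with coordinate $z$, and $\Gamma$ acts faithfully by rotations. The marked points are $0$, $\infty$ and the orbit of $1$. We allow $\sigma=1$. Write $M=M_\sigma$ and $\fs=\ft^\sigma$. By \eqref{d},
\begin{equation}\label{d3}
d=\dim U-r_\sigma .
\end{equation}
Let $N(\sigma;\lambda,\mu,\nu)$ be the number of equivariant dormant opers with exponents $\kappa(\lambda),\kappa(\mu),\kappa(\nu)$ at $0,1,\infty$.

An equivariant $T$-bundle with invariant frames at $0$ and $\infty$ has degree $\Nm\gamma$ for a unique $\gamma\in P_\sigma$, which we call its \emph{reduced degree}. The stack of equivariant $G$-bundles with such frames locally, with or without Iwahori level, has components indexed by $P_\sigma/M$ \cite{He}. For a bundle induced from $T$, the index is the class of the reduced degree.

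\subsection{An identity of cycles}\label{cycles}

On the line with coordinate $y=z^p$, let $\sB$ be the neutral component of the stack of equivariant $G$-bundles with Iwahori level at $0$ and $\infty$. It is smooth and irreducible. Let $I$ be the Iwahori subgroup at $0$, and let $I^-\subset G(k[y^{-1}])^\sigma$ be the opposite one. By the Birkhoff decomposition \cite[Proposition 1.1]{HNY}, the points of $\sB$ are the double cosets $I^-wI$ with $w\in W^\sigma\ltimes M$, and $w=1$ is the open point. The automorphism group of the point $w$ is $I^-\cap wIw^{-1}$. Its Lie algebra is $\fs\oplus\fu_w$, where $\fu_w$ is spanned by the $\ell(w)$ root vectors of the negative affine roots $\beta$ with $w^{-1}\beta>0$.

Let $\sH$ be the stack of pairs $(\cF,\phi)$ with $\cF\in\sB$ and $\phi\in H^0(\ad\cF)$. Let
\[
\xi:\sH\to\fs
\]
be the image of $\phi$ in $\Lie I/\Lie I^+$ at $0$.

If $\xi$ is regular, then $\phi$ is everywhere regular semisimple, because its invariants are constant. So it reduces the structure group to $T$. Now $T$-bundles on $\bbP^1$ are rigid, and an element of $\fs\oplus\fu_w$ with regular first component is conjugate to that component. Hence over the regular locus $\fs^\reg$ the stack $\sH$ is a disjoint union of copies of $\fs^\reg\times BT^\sigma$, one for each $w$. Let $\Lambda_w$ be the closure of the copy indexed by $w$. These are locally finite in $\sH$, and have dimension $0$.

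The part of $\xi^{-1}(0)$ above the point $w$ is the quotient of $\fu_w$ by a group of dimension $r_\sigma+\ell(w)$. Its closure $C_w$ is irreducible of dimension $-r_\sigma$. The $C_w$ are the components of $\xi^{-1}(0)$, and $C_1$ is the zero section $\{\phi=0\}$. Let $m(w,w')$ be the multiplicity of the ideal $(\xi)$ in the local ring of $\Lambda_w$ at the generic point of $C_{w'}$, computed on a smooth chart. It is zero if $C_{w'}\not\subset\Lambda_w$.

\begin{proposition}\label{springer}
For every $w'$, we have $\sum_w(-1)^{\ell(w)}m(w,w')=\delta_{w',1}$.
\end{proposition}
\begin{proof}
Above the open point, $\sH=\fs\times BT^\sigma$. This gives the case $w'=1$.

Otherwise choose a simple affine root $\alpha$ with $w'\alpha<0$, and let $s$ be its reflection. Enlarging $I$ to the corresponding minimal parahoric subgroup makes $\sB$ a $\bbP^1$-bundle. For $(\cF,\phi)\in\sH$, the section $\phi$ defines a vector field on the fiber through $\cF$. The zeros of this vector field are the Iwahori structures in that fiber which $\phi$ preserves. Let $\sH^s\subset\sH$ be the open substack where the vector field is not identically zero. It contains the generic point of every $\Lambda_w$. It also contains that of $C_{w'}$, because $\fu_{w'}$ contains the root vector of $w'\alpha$.

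On $\sH^s$ the zeros of the vector field form a finite flat double cover. Exchanging them defines an involution $\iota$ of $\sH^s$. It transforms $\xi$ by the linear part of $s$, so it preserves the ideal $(\xi)$. It carries $\Lambda_w$ to $\Lambda_{ws}$. Where $\xi=0$ the zero is double, so $\iota$ fixes the generic point of $C_{w'}$. Therefore $m(w,w')=m(ws,w')$ for all $w$, and the terms cancel in pairs.
\end{proof}

\subsection{Opers with generic exponents}

Fix $\mu\in D_1$ with $\bar\mu\in M$. Let $\sX\subset\fs\times\Op(\Sigma)^\Gamma$ be the closed subscheme of pairs consisting of $\zeta\in\fs$ and an oper such that:
\begin{enumerate}
\item the exponent at $0$ has the same image in $\fc$ as $\zeta$;
\item the singularity at $1$ is apparent of type $\mu$.
\end{enumerate}
Apply Lemma \ref{apparent} along the orbit of $1$. We obtain an equivariant connection $(E^\reg,\nabla)$ with poles only at $0$ and $\infty$. From now on $D=\nabla_{z\partial_z}$ and $\psi=D^p-D$.

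The section $\psi$ of $\ad E^\reg$ is global. So its invariants are constant, and equal to those of its value at $0$, namely those of $\zeta-\zeta^{[p]}$. By Lemma \ref{valuative}, \emph{$\sX$ is finite over $\fs$}.

The $T$-bundle induced by the $B$-reduction of an oper is $\rho(\omega)$, which has reduced degree $\bar\rho$. Hence the component of $E^\reg$ is that of $\bar\rho-(\bar\mu+\bar\rho)$, which is the neutral one.

Consider a point of the geometric generic fiber of $\sX\to\fs$. There $\psi$ is regular semisimple. So $E^\reg$ has a unique horizontal $T$-reduction with exponent $\zeta$ at $0$. It is equivariant. It has invariant frames at $0$ and $\infty$, because the value of $\psi$ there is $G^\sigma$-conjugate into $\fs$. We define the \emph{weight} of the point to be the negative of the reduced degree of this $T$-bundle. The weight lies in $M$. Let $\eta_\mu[\gamma]$ be the length of the part of the geometric generic fiber with weight $\gamma$, and put
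\[
\eta_\mu=\sum_\gamma\eta_\mu[\gamma]e^\gamma\in\bbZ[M].
\]

\begin{lemma}\label{eta}
The element $\eta_\mu$ is $W^\sigma$-invariant. If $\eta_\mu[\gamma]\ne0$, then $\bar\mu-\gamma$ is a nonnegative real combination of the positive roots of $\check G_\sigma$.
\end{lemma}
\begin{proof}
The group $W^\sigma$ acts on $\sX$ through $\zeta$, and transforms the weights accordingly. This proves the first assertion.

The $T$-reduction gives a horizontal $B^-$-reduction of $E^\reg$. Let $w\in W$ be the generic relative position of the oper reduction with respect to it. In a suitable rational frame of the oper reduction, the connection form lies in $\Ad(w^{-1})\fb^-$. It has nonzero components along all the negative simple roots. This forces $w=1$.

Let $\varpi$ be a $\sigma$-invariant dominant character of $T$, and consider the Weyl module of highest weight $\varpi$. The oper reduction gives a line subbundle of the vector bundle associated with $E$, of degree $m\la\varpi,\bar\rho\ra$. The $B^-$-reduction gives a line quotient of the vector bundle associated with $E^\reg$, of degree $-m\la\varpi,\gamma\ra$. As $w=1$, the rational map from the first line bundle to the second is nonzero. By Lemma \ref{apparent}, its only poles are at the $m$ points of the orbit of $1$, and they have order at most $\la\varpi,\mu+\rho\ra$. Comparing degrees gives $\la\varpi,\gamma\ra\le\la\varpi,\bar\mu\ra$. These $\varpi$ span the cone of dominant coweights of $\check G_\sigma$.
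\end{proof}

\subsection{Analogue of the Kac--Walton formula}

\begin{theorem}\label{KWthm}
Let $\lambda,\nu\in D^0_\sigma$, and let $\mu\in D_1$ with $\bar\mu\in M$. Then
\begin{align*}
N(\sigma;\lambda,\mu,\nu)&=\sum_{u\in W^\sigma,\ \delta\in M}\sgn(u)\,\eta_\mu[u(\nu^*+\rho_\sigma)+p\delta-\lambda-\rho_\sigma]\\
&=\la\chi_\lambda\,\eta_\mu\,\chi_\nu\ra_\sigma .
\end{align*}
\end{theorem}
\begin{proof}
The second equality is Lemma \ref{fourier}(2). For the first, let $O=k[[\xi_1,\dots,\xi_{r_\sigma}]]$ be the completed local ring of $\fs$ at $0$. Let $\sX_O$ be the base change of $\sX$ along $\zeta=\kappa(\lambda)-\xi$. It is finite over $O$, so it is the disjoint union of its complete local schemes. Let $\Xi$ be the set of its closed points whose exponent at $\infty$ is conjugate to $\kappa(\nu)$.

\smallskip\noindent\emph{Step 1: passage to Higgs bundles.}
Let $x\in\Xi$. At $x$ the invariants of $\psi$ vanish. So $\psi$ is nilpotent in every Artinian deformation of $(E^\reg,\nabla)$, and \eqref{JD} gives $D=D_0+\phi$ on all of $\bbP^1$. At $x$ the residues of $D$ are semisimple, so they equal those of $D_0$. Hence $D_0$ has types $\lambda$ and $\nu$, at $x$ and in every deformation.

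By Lemma \ref{cartier}, $(E^\reg,D_0)$ descends to a bundle $\cF$ with Iwahori level at $0$ and $\infty$, and $\phi\in H^0(\ad\cF)$. In $P_\sigma/M$ we have
\[
0=[E^\reg]=p[\cF]+(\lambda+\rho_\sigma)+(\nu+\rho_\sigma)=p[\cF].
\]
So $\cF\in\sB$. The exponent of $D$ at $0$ is $\kappa(\lambda)-\xi(\cF,\phi)$. Since $\ft\to\fc$ is \'etale at $\kappa(\lambda)$, the two meanings of $\xi$ agree.

Let $\sH'\to\sH$ be the $G/B$-bundle which adds a $B$-reduction of the fiber at $y=1$. By Section \ref{jordan} and Lemmas \ref{cartier} and \ref{apparent}, the deformations of the point of $\sH'$ just constructed are the same as the equivariant deformations of $(E,\nabla)$ which remain apparent of type $\mu$ at $1$. By Lemma \ref{equations}(1) there are no infinitesimal automorphisms. So these deformations have a universal ring $R_x$, which is a completed local ring of an \'etale chart of $\sH'$. By Lemma \ref{equations}(2),
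\begin{equation}\label{local}
\cO_{\sX_O,x}=R_x/(F_1,\dots,F_d).
\end{equation}
The dormant opers are cut out in $\sX_O$ by $\phi=0$, and this equation implies $\xi=0$. Thus
\begin{equation}\label{N}
N(\sigma;\lambda,\mu,\nu)=\sum_{x\in\Xi}\operatorname{length}R_x/(\phi,F).
\end{equation}

\smallskip\noindent\emph{Step 2: conservation of number.}
Let $R_{x,w}$ be the quotient of $R_x$ defined by the inverse image of $\Lambda_w$. It is zero for almost all $w$. Otherwise it has pure dimension $\dim U$, which is $r_\sigma+d$ by \eqref{d3}. By \eqref{local}, $(\xi,F)$ is a system of parameters. We compute its multiplicity $e(\xi,F;R_{x,w})$ in two ways, using the associativity formula \cite{Le}. For a system of parameters $(\mathbf a,\mathbf b)$ of an equidimensional complete local ring $A$, that formula reads
\[
e(\mathbf a,\mathbf b;A)=\sum_{\mathfrak q}e(\mathbf a;A_{\mathfrak q})\,e(\mathbf b;A/\mathfrak q),
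\]
where $\mathfrak q$ runs over the minimal primes of $(\mathbf a)$.

First take $\mathbf a=\xi$. Each $\mathfrak q$ lies over the generic point of some $C_{w'}$. The first factor is then $m(w,w')$, because $\Spec R_x\to\sH$ is flat with regular fibers. By Proposition \ref{springer}, only the zero section survives in the alternating sum. The ring $R_x/(\phi)$ is zero or regular of dimension $d$. Hence
\begin{equation}\label{first}
\sum_w(-1)^{\ell(w)}e(\xi,F;R_{x,w})=e(F;R_x/(\phi))=\operatorname{length}R_x/(\phi,F).
\end{equation}

Next take $\mathbf a=F$. Each $R_{x,w}/\mathfrak q$ is finite over $O$ and has dimension $r_\sigma$. So $\mathfrak q$ lies over the generic point of $O$, and the second factor is the rank over $O$. Since $\Lambda_w$ is smooth over $\fs^\reg$, the localization at $\mathfrak q$ is regular, and the first factor is a length. Writing $K$ for the fraction field of $O$, we get
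\begin{equation}\label{second}
e(\xi,F;R_{x,w})=\dim_K\bigl(R_{x,w}/(F)\bigr)\otimes_OK .
\end{equation}

\smallskip\noindent\emph{Step 3: the weight on $\Lambda_w$.}
By Grothendieck's existence theorem, the description of $(E^\reg,D)$ by $(\cF,\phi)$ holds over $R_x/(F)$, and hence over its generic fiber. That fiber is the disjoint union of the schemes $\Spec(R_{x,w}/(F))\otimes K$.

On the piece indexed by $w$, take the $T$-reduction of $\cF$ on which $\phi=\xi$. The Iwahori structure at $0$ is the standard one for this reduction. Let $\delta\in M$ be the reduced degree, and let $v\in W^\sigma$ be the position of the Iwahori structure at $\infty$. If $\bar w$ is the linear part of $w$, then $v=\bar w^{-1}w_0$, because $I^-$ is defined by $B^-$. The map $w\mapsto(\delta,v)$ is a bijection onto $M\times W^\sigma$, and $(-1)^{\ell(w)}=\sgn(vw_0)$.

By Lemma \ref{cartier}, the corresponding $T$-reduction of $E^\reg$ has reduced degree $p\delta+(\lambda+\rho_\sigma)+v(\nu+\rho_\sigma)$. Its exponent at $0$ is $\zeta$. So, with $u=vw_0$, the weight on this piece is
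\[
\gamma(w)=u(\nu^*+\rho_\sigma)-p\delta-\lambda-\rho_\sigma .
\]
These weights are distinct, as $\nu^*+\rho_\sigma$ lies in an open alcove.

Conversely, consider a point of weight $\gamma(w)$ in the geometric generic fiber of $\sX_O$. By the residue theorem, its exponent at $\infty$ is $-\Nm\gamma(w)-\zeta$. This specializes to $v\kappa(\nu)$. So the point specializes into $\Xi$, and lies on the piece indexed by $w$. Since $\Spec K$ maps to the generic point of $\fs$, equation \eqref{second} gives
\[
\sum_{x\in\Xi}e(\xi,F;R_{x,w})=\eta_\mu[\gamma(w)].
\]
Together with \eqref{N} and \eqref{first}, this proves the theorem.
\end{proof}

\section{Verlinde formula for dormant opers}\label{Ver}

\subsection{Verlinde formula for basic cases}

We begin with the case where $\Gamma$ is trivial.

\begin{theorem}\label{untwisted}
Let $G$ be any adjoint simple group, with $p>h$. For $2g-2+n>0$ and $\lambda_1,\dots,\lambda_n\in D_1^0$,
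\[
N_g(\vec\lambda)=\sum_{t\in\cA_1}\chi_{\lambda_1}(t)\cdots\chi_{\lambda_n}(t)\left(\frac{p^r}{\Delta(t)}\right)^{g-1}.
\]
\end{theorem}
\begin{proof}
Take $\sigma=1$ and $\lambda=0$ in Theorem \ref{KWthm}. By Lemma \ref{unit}, $\la\eta_\mu\chi_\nu\ra_1=\delta_{\nu,\mu^*}$ for all $\mu,\nu\in D^0_1$. By Lemma \ref{fourier}(1), $\eta_\mu=\chi_\mu$ on $\cA_1$. Theorem \ref{KWthm} now gives the case $(g,n)=(0,3)$.

In general, degenerate to a curve whose components have genus $0$ and three special points. By \eqref{column}, the right side satisfies the rule of Proposition \ref{glue}, for separating and for nonseparating nodes.
\end{proof}

For $G=\mathrm{PGL}_2$, $g=2$ and $n=0$, this is Mochizuki's number $(p^3-p)/24$. For projective linear groups and curves without marked points, it is Joshi's formula.

\begin{proposition}\label{etale}
Let $\Sigma\to X$ be a connected admissible $\Gamma$-cover which is unramified at the marked points. Then
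\[
N_\Sigma(\vec\mu)=\sum_{t\in\cA_\sigma}\chi_{\mu_1}(t)\cdots\chi_{\mu_n}(t)\left(\frac{p^r}{\Delta(t)}\right)^{g-1}.
\]
\end{proposition}
\begin{proof}
We may assume $\sigma\ne1$, so that $g\ge1$. We may also assume that $\Sigma$ is obtained from the trivial cover of a curve of genus $g-1$ by identifying two fibers through $\sigma$. An equivariant oper on a trivial cover is an oper on its base. So Proposition \ref{glue} gives $N_\Sigma(\vec\mu)=\sum_\nu N_{g-1}(\vec\mu,\nu,\sigma(\nu)^*)$. Substitute Theorem \ref{untwisted} and apply \eqref{column}. Only the $\sigma$-fixed points of $\cA_1$ contribute, and we conclude by Lemma \ref{fourier}(3).
\end{proof}

When $\sigma\ne1$, no label at a ramified point acts as a unit, so we identify $\eta_\mu$ by a different argument.

\begin{theorem}\label{basic}
For $\lambda,\nu\in D^0_\sigma$ and $\mu\in D^0_1$, we have
\[
N(\sigma;\lambda,\mu,\nu)=\la\chi_\lambda\chi_\mu\chi_\nu\ra_\sigma .
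\]
\end{theorem}
\begin{proof}
Take $n\ge1$ copies of the cover of Section \ref{KW}, with labels $\mu_1,\dots,\mu_n\in D^0_1$ at the points $1$. Glue them cyclically, joining $\infty$ on each copy to $0$ on the next. The result is a connected admissible cover of a curve of genus one, unramified at its marked points.

By Theorem \ref{KWthm}, the numbers $N(\sigma;\lambda,\mu,\nu^*)$ form the matrix of multiplication by $\eta_\mu$ on the functions on $\cA_\sigma$. By Proposition \ref{glue}, the number of dormant opers on our cover is the trace of a product of these matrices. Comparing with Proposition \ref{etale}, we get
\[
\sum_{t\in\cA_\sigma}\eta_{\mu_1}(t)\cdots\eta_{\mu_n}(t)=\sum_{t\in\cA_\sigma}\chi_{\mu_1}(t)\cdots\chi_{\mu_n}(t).
\]
Thus the two families of vectors $(\eta_\mu(t))_\mu$ and $(\chi_\mu(t))_\mu$, both indexed by $t$, have the same moments. So there is a permutation $\pi$ of $\cA_\sigma$ such that
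\begin{equation}\label{perm}
\eta_\mu=\chi_\mu\circ\pi\quad\text{on }\cA_\sigma
\end{equation}
for all $\mu\in D_1^0$. We must show that $\pi=1$.

We first extend \eqref{perm} to all $\mu\in D_1$ with $\bar\mu\in M_\sigma$. By Lemma \ref{labels}, we can write $\mu_0+\rho=w(\mu+\rho)+p\varpi$, with $\mu_0\in D^0_1$, $w\in W$ and $\varpi\in P$. The weights $\mu$ and $\mu_0$ define the same exponent. So Theorem \ref{KWthm} gives $\eta_\mu=\eta_{\mu_0}$ on $\cA_\sigma$. Also $\chi_\mu=\sgn(w)\chi_{\mu_0}$ on $\cA_1$. The map $x\mapsto wx+p\varpi$ preserves the fundamental alcove, so it has length zero. Hence $\sgn(w)=(-1)^{\la2\rho_G,\varpi\ra}$, where $2\rho_G$ is the sum of the positive roots of $G$. Now $p$ is odd, $p\varpi\in Q+(1-\sigma)P$, and $2\rho_G$ takes even values on this lattice. So $\sgn(w)=1$, and \eqref{perm} holds for $\mu$.

Let $\lambda\in D^0_\sigma$. The fundamental weights of $\check G$ restrict onto those of $\check G_\sigma$, so $\lambda=\bar\mu$ for some dominant $\mu$. The coroot $\check\theta_1$ is $\sigma$-invariant and is a coroot of $\check G_\sigma$. Hence $\la\mu,\check\theta_1\ra\le\la\lambda,\check\theta_\sigma\ra$, and $\mu\in D_1$. Order the weights by the real cone of positive roots. By Lemma \ref{eta},
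\[
\chi_\mu|_{\check T^\sigma}=\chi_\lambda+\text{lower terms},\qquad
\eta_\mu=\eta_\mu[\lambda]\,\chi_\lambda+\text{lower terms}.
\]
The lower terms involve only $\chi_{\lambda'}$ with $\lambda'\in M_\sigma$ and $\lambda'<\lambda$, and such $\lambda'$ lie in $D^0_\sigma$. By \eqref{perm} and induction, composition with $\pi$ is triangular in the basis $\{\chi_\lambda\}$, with the nonnegative diagonal entries $\eta_\mu[\lambda]$. It has finite order, so it is the identity.
\end{proof}

\subsection{Verlinde formula for general covers}

\begin{theorem}\label{main}
Let $G$ be an adjoint simple group in characteristic $p>h$, and let $\Gamma=\la\sigma\ra$ be a cyclic group of diagram automorphisms. Let $\Sigma\to X$ be a connected admissible $\Gamma$-cover of a stable $n$-pointed curve of genus $g$. Assume that the nontrivial ramification types at the marked points can be grouped into $a\ge0$ pairs of mutually inverse elements; this is automatic unless $|\Gamma|=3$. Then, for all labels $\lambda_i\in D^0_{\tau_i}$, the scheme of equivariant dormant opers is finite of length
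\[
N_\Sigma(\vec\lambda)=\sum_{t\in\cA_\sigma}\chi_{\lambda_1}(t)\cdots\chi_{\lambda_n}(t)
\left(\frac{p^r}{\Delta(t)}\right)^{g-1+a}\left(\frac{\Delta_\sigma(t)}{p^{r_\sigma}}\right)^{a}.
\]
Here $\chi_{\lambda_i}$ is the irreducible character of $\check G_{\tau_i}$ with highest weight $\lambda_i$.
\end{theorem}
\begin{proof}
The case $a=0$ is Proposition \ref{etale}. Let $a\ge1$, and number the points so that the pairs are $(p_{2j-1},p_{2j})$ for $1\le j\le a$. We use a degeneration of the kind used in \cite[\S4]{HK2}. Start from the trivial cover of a curve of genus $g$ which carries the unramified marked points. Attach $a$ copies of the cover of Section \ref{KW} along the orbit of $1$. By Proposition \ref{glue} and Theorem \ref{basic},
\[
N_\Sigma(\vec\lambda)=\sum_{\nu_1,\dots,\nu_a\in D^0_1}N_g(\lambda_{2a+1},\dots,\lambda_n,\nu_1^*,\dots,\nu_a^*)\prod_{j=1}^a\la\chi_{\lambda_{2j-1}}\chi_{\nu_j}\chi_{\lambda_{2j}}\ra_\sigma .
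\]
If the central component is rational with two special points, we contract it. The equation then holds with $N_0(\nu,\nu')=\delta_{\nu',\nu^*}$, which is also given by the formula of Theorem \ref{untwisted}.

Write $N_g$ as a sum over $t\in\cA_1$. By \eqref{column},
\[
\sum_{\nu\in D_1^0}\chi_{\nu^*}(t)\,\la\chi_\lambda\chi_\nu\chi_{\lambda'}\ra_\sigma
=\chi_\lambda(t)\chi_{\lambda'}(t)\,\frac{p^r}{\Delta(t)}\,\frac{\Delta_\sigma(t)}{p^{r_\sigma}}
\]
for $t\in\cA_\sigma$, and the sum vanishes for the other $t$. Apply this for each $j$.
\end{proof}

\subsection{Comparison with conformal blocks}

Let $\check Z$ be the center of $\check G$, and put $c=p-h$.

\begin{corollary}\label{blocks}
In the situation of Theorem \ref{main}, suppose that $G$ is simply-laced. Take a smooth connected complex $\Gamma$-cover with the same genus and ramification types. Consider the twisted conformal blocks of $\Lie\check G$ on it, of level $c$ and with weights $\vec\lambda$. At the ramified points the weights are indexed by standard automorphisms, as in \cite[\S6.2]{HK2}. This space has dimension
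\[
|\check Z|^{\,g-1+a}\,|\check Z^\sigma|^{\,1-a}\,N_\Sigma(\vec\lambda).
\]
\end{corollary}
\begin{proof}
The dimension is
\[
\frac{|T_c|^{g-1+a}}{|T_c^\sigma|^a}\sum_{t\in T_c^{\sigma,\reg}/W^\sigma}\frac{\chi_{\lambda_1}(t)\cdots\chi_{\lambda_n}(t)\,\Delta_\sigma(t)^a}{\Delta(t)^{g-1+a}},
\]
where $T_c\subset\check T$ is the annihilator of $pQ$. This formula is derived in \cite[Theorem 6.9]{HK2} from a vanishing conjecture. By \cite[Remark 6.10]{HK2} it coincides with the formula of \cite[Theorem 1.2]{DM}, which does not depend on that conjecture.

Since $p$ is prime to $|\check Z|$, we have $T_c=\check Z\times\check T[p]$ and $T_c^\sigma=\check Z^\sigma\times\check T^\sigma[p]$. The summand is invariant under $\check Z^\sigma$, because $\lambda_i\in M_{\tau_i}$. Now compare with Theorem \ref{main}.
\end{proof}

If $G$ is not simply-laced, then $\Lie\check G$ is the fixed algebra of a diagram automorphism $\sigma'$ of a simple Lie algebra $\fg'$ of type $A_{2n-1}$, $D_n$ or $E_6$.

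\begin{corollary}\label{hong}
Let $G$ be non-simply-laced, and let $\lambda,\mu,\nu\in D_1^0$. Then $N_0(\lambda,\mu,\nu^*)$ is the structure constant $c_{\lambda,\mu}^\nu$ of Hong's fusion ring of the twisted affine Lie algebra $\hat L(\fg',\sigma')$ at level $c$.
\end{corollary}
\begin{proof}
By \cite{Ho1,Ho2} (see \cite[Theorem 6.2]{HK2}),
\[
c_{\lambda,\mu}^\nu=|T'|^{-1}\sum_{t\in T'^{\,\reg}/W}\chi_\lambda(t)\chi_\mu(t)\chi_{\nu^*}(t)\Delta(t),
\]
where $T'\subset\check T$ is the annihilator of $pQ$. As before, $T'=\check Z\times\check T[p]$ and the summand is $\check Z$-invariant. So this equals $\la\chi_\lambda\chi_\mu\chi_{\nu^*}\ra_1$, and Theorem \ref{untwisted} applies.
\end{proof}

\begin{remark}
Every group of diagram automorphisms is cyclic of order at most $2$ unless $G$ has type $D_4$. For $D_4$, we have not treated the group $S_3$, nor triality covers whose ramification types do not pair up. These cases are also excluded by \cite[Assumption 6.8]{HK2}.
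\end{remark}

\end{document}
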